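\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\title[Unipotent flows on products]{Ergodicity of unipotent flows on products of infinite-volume hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which subgroups of the horospherical group act ergodically, and which act recurrently, for the Burger-Roblin measure on a product of infinite-volume hyperbolic manifolds with finite Bowen-Margulis-Sullivan measures. In particular, the horocycle flow on a geometrically finite surface with critical exponent $0<\delta<1$ has ergodic index $\lfloor 1/(1-\delta)\rfloor$.
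\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
Let $\mathcal M=\Gamma\backslash\HH^{d+1}$ be a hyperbolic manifold, where $d\geq1$ and $\Gamma$ is a torsion-free discrete subgroup of $G=\SO^\circ(d+1,1)$. The frame bundle of $\mathcal M$ is $\Gamma\backslash G$, and the horospherical subgroup $N\cong\RR^d$ acts on it by right translation. For $d=1$ this action is the \emph{horocycle flow}. We study the ergodicity of such actions on \emph{products} of frame bundles of \emph{infinite volume}.

In finite volume the matter is settled by Moore's theorem \cite{Moore}: every non-trivial element of $N$ is mixing, so all its Cartesian powers are ergodic. In infinite volume the natural invariant measure is the \emph{Burger-Roblin measure}. It was introduced by Burger \cite{Burger} and Roblin \cite{Roblin}, and its ergodicity under $N$ on the frame bundle is due to Winter \cite{Winter}. Since this measure is infinite, its ergodicity need not pass to subgroups or to products.

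Subgroups were first considered by Mohammadi and Oh \cite{MO1}. They proved that one-parameter subgroups of $N$ are ergodic when $d=2$, $\Gamma$ is convex cocompact, and the critical exponent $\delta$ exceeds one. Maucourant and Schapira \cite{MS2} treated all Zariski dense $\Gamma$ with finite Bowen-Margulis-Sullivan measure and $d\geq 2$: a connected subgroup $U<N$ is ergodic if $\dim U>d-\delta$, and almost all of its orbits diverge if $\dim U<d-\delta$. Dufloux obtained related results in \cite{Du1}, and in \cite{Du2} he proved recurrence in the case of equality for convex cocompact $\Gamma$.

Much less is known for products. Kakutani and Parry \cite{KP} discovered that in infinite measure the $k$-th Cartesian power of a transformation may be ergodic while the $(k+1)$-st is not; $k$ is then called the \emph{ergodic index}. Their examples are Markov shifts, and further examples have been built by cutting and stacking, cf.\ \cite{AS,Dan}. For horospherical actions, Mohammadi and Oh classified the joinings of Burger-Roblin measures \cite{MO2}, as well as the invariant Radon measures on products with one compact factor \cite{MO3}. Neither result concerns the product of two Burger-Roblin measures, which is not a joining because its marginals are not locally finite. As far as we know, it has remained open whether the Cartesian square of the horocycle flow on a geometrically finite surface of infinite area is ergodic.

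We answer this question, and more generally give the analogue of Moore's theorem for every subgroup of the horospherical group of a product. Products are the natural higher rank setting for the problem. Indeed, Fraczyk and Lee \cite{FL} have shown that a Zariski dense discrete subgroup of a semisimple group which admits a finite Bowen-Margulis-Sullivan measure is virtually a product of higher rank lattices and discrete subgroups of rank one factors.

\subsection{The setting}
We use the upper half-space model of $\HH^{d+1}$, with boundary $\RR^d\cup\{\infty\}$ and base point $o=(0,1)$. The group $N$ consists of the translations $n_v$, and we identify it with $\RR^d$. Let $L<G$ be the group of orientation-preserving linear similarities of $\RR^d$. We write $|\ell|$ for the ratio of $\ell\in L$, and $a_T\in L$ for dilation by $T>0$. Then
\begin{equation}\label{comm}
\ell\, n_v\,\ell^{-1}=n_{\ell v}\qquad\forall\,\ell\in L,\ v\in N.
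\end{equation}

Let $\Lambda$ be the limit set of $\Gamma$ and $\delta$ its critical exponent. We call $\Gamma$ \emph{admissible} if it is torsion-free and Zariski dense, $\delta<d$, and its Bowen-Margulis-Sullivan measure is finite. Every torsion-free, Zariski dense, geometrically finite group of infinite covolume is admissible, and in that case $d-\delta$ is the Hausdorff codimension of $\Lambda$ \cite{Sul2}. For $d=1$, Zariski dense means non-elementary.

Now fix admissible groups $\Gamma_i<G_i=\SO^\circ(d_i+1,1)$, for $i\in[k]:=\{1,\dots,k\}$. Let $X_i=\Gamma_i\backslash G_i$, with Burger-Roblin measure $m_i$ (the definition is recalled in Section \ref{measures}). Put
\[
X=\prod_i X_i,\qquad m=\bigotimes_i m_i,\qquad N=\bigoplus_i N_i,\qquad L=\prod_iL_i .
\]
For $J\subset[k]$, the corresponding objects formed from the factors in $J$ are denoted $X_J$, $m_J$, $N_J$, and $p_J:N\to N_J$ is the projection. We set
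\[
c_i:=d_i-\delta_i>0,\qquad c(J):=\sum_{j\in J}c_j,\qquad c:=c([k]).
\]

Let $H$ be any subgroup of $N$; it need not be closed or connected. A function $F\in L^\infty(X,m)$ is \emph{$H$-invariant} if, for each $h\in H$, $F(xn_h)=F(x)$ almost everywhere. We say that $H$ is \emph{ergodic} if all such functions are constant. We say that $H$ is \emph{recurrent} if, for every Borel set $E$ and almost every $x\in E$, the set $\{h\in H: xn_h\in E\}$ is unbounded. Given a linear subspace $V\subset N$, a point $x$ is \emph{$V$-divergent} if $v\mapsto xn_v$ is a proper map from $V$ to $X$. Integrals over subspaces are taken with respect to Lebesgue measure, and $B_T$ is the closed ball of radius $T$ about $0$ in $N$.

\subsection{Main results}
In the following theorems, $H$ is a subgroup of $N$ and $V$ is its linear span.

\begin{thm}\label{ergthm}
The group $H$ acts ergodically on $(X,m)$ if and only if
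\[
\dim p_J(V)\geq\sum_{j\in J}(d_j-\delta_j)\qquad\text{for every }J\subset[k].
\]
\end{thm}

\begin{thm}\label{recthm}
The following are equivalent:
\begin{enumerate}
\item $H$ is recurrent on $(X,m)$.
\item $\dim(V\cap N_I)\geq c(I)$ for some non-empty $I\subset[k]$.
\item $\int_V\prod_{i}(1+|v_i|)^{\delta_i-d_i}\,dv=\infty$.
\end{enumerate}
If these conditions fail, then $m$-almost every point is $V$-divergent.
\end{thm}

A recurrent subgroup need not be ergodic. To describe the invariant functions in general, let
\[
\rho(J):=\dim p_J(V)-c(J)\qquad(J\subset[k]).
\]
The number $\dim p_J(V)$ is the rank of a family of linear functionals on $V$. Hence $\rho$ is submodular: $\rho(J\cap J')+\rho(J\cup J')\leq\rho(J)+\rho(J')$. The sets at which $\rho$ is minimal are therefore closed under intersection. Let $J_*$ be the smallest of them.

\begin{thm}\label{decthm}
Almost every point of $X_{J_*}$ is $p_{J_*}(V)$-divergent. The $H$-invariant functions on $X$ are exactly the pullbacks of the $p_{J_*}(H)$-invariant functions on $X_{J_*}$.
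\end{thm}

In the ergodic case we also find the growth rate of ergodic integrals.

\begin{thm}\label{growththm}
Assume that $V$ is ergodic. Let $f\in C_c(X)$ be non-negative, with $m(f)>0$. Then for $m$-almost every $x$,
\[
\lim_{T\to\infty}\frac{1}{\log T}\log\int_{V\cap B_T}f(xn_v)\,dv=\dim V-\sum_{i=1}^k(d_i-\delta_i).
\]
\end{thm}

For surfaces, the first two theorems give the following.

\begin{cor}\label{surfcor}
Let $X_1,\dots,X_k$ be the unit tangent bundles of non-elementary geometrically finite hyperbolic surfaces of infinite area, and let $t_1,\dots,t_k$ be non-zero real numbers. If $\sum_i(1-\delta_i)\leq1$, then the flow
\[
(x_1,\dots,x_k)\mapsto(x_1n_{st_1},\dots,x_kn_{st_k}),\qquad s\in\RR,
\]
and its time-one map are ergodic and recurrent. Otherwise almost every orbit diverges. In particular, the horocycle flow on such a surface has ergodic index $\lfloor 1/(1-\delta)\rfloor$.
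\end{cor}

\begin{remark}
The Cartesian square of the horocycle flow is thus ergodic exactly when $\delta\geq\frac12$. By Beardon's theorem \cite{Beardon}, this holds whenever there is a cusp. The critical exponents of pairs of pants fill out $(0,1)$, cf.\ \cite{McM}, so every positive integer is the ergodic index of some horocycle flow. In higher dimensions, Theorem \ref{ergthm} shows that the horospherical action of an admissible group has ergodic index $\lfloor d/(d-\delta)\rfloor$.
\end{remark}

\begin{remark}
Take five surfaces with $\delta_i=\frac12$, and let $V=\{(s,s+t,t,t,t):s,t\in\RR\}$. Then $V$ is recurrent, by Theorem \ref{recthm} with $I=\{1,2\}$. It is not ergodic, and $J_*=\{3,4,5\}$.
\end{remark}

\begin{remark}
For $k=1$, connected $H$ and strict inequalities, Theorems \ref{ergthm} and \ref{recthm} reduce to the results of \cite{MO1,MS2}. Our proof does not distinguish $k=1$, and it places every case of equality on the ergodic side. (The introduction of \cite{MS2} summarizes \cite{MO1} as an ``if and only if'' statement, but the theorems proved in \cite{MS2} leave out equality.) Zariski density is essential here. For a Fuchsian lattice acting on $\HH^3$ one has $d-\delta=1$, yet almost every orbit of a one-parameter subgroup of $N$ diverges.
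\end{remark}

\subsection{Overview of article}
In Section \ref{measures} we recall the measures involved, and compare integrals over $N$-orbits with the Patterson-Sullivan measures on these orbits. Section \ref{divsec} proves divergence by averaging over the conjugates of $V$ under $L$. This is the device behind Marstrand's projection theorem, which also underlies \cite{MO1,MS2,Du1}.

Recurrence is proved in Section \ref{recsec}. If it fails, then the Patterson-Sullivan measure of a tube around $V$ is bounded uniformly in the base point. However, the mean of the Patterson-Sullivan measures is an explicit power of the coordinates, and it gives the tube infinite mass. This first moment argument includes the case of equality, and takes the place of the Besicovitch-Federer theory used in \cite{Du2}.

In Section \ref{mautsec} we show that a function invariant under a recurrent subgroup is independent of one of the coordinates. The argument is a form of the shearing technique of Ratner \cite{Ratner}, which was brought to infinite volume in \cite{MO1}. We shear only in directions that normalize $N$, and for this reason we need no control on the distribution of return times. Theorems \ref{ergthm}--\ref{decthm} are deduced in Section \ref{proofsec}, and Theorem \ref{growththm} in Section \ref{growthsec}.

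\section{Patterson-Sullivan Measures on $N$-Orbits}\label{measures}
\subsection{One factor}
Let $\Gamma<G$ be admissible, and let $\{\nu_z\}_{z\in\HH^{d+1}}$ be its Patterson-Sullivan density \cite{Pat,Sul1}. Each $\nu_z$ has support $\Lambda$. For $g\in G$, define a Radon measure on $N=\RR^d$ by
\[
d\mu_g(v)=(1+|v|^2)^{\delta}\,d\big((g^{-1})_*\nu_{go}\big)(v).
\]
This is the Patterson-Sullivan measure on the orbit $gN$, written as in \cite[Section 4.2]{Ed} for $d=1$. It depends only on $x=\Gamma g$, and we also denote it by $\mu_x$. Its support is $g^{-1}\Lambda\setminus\{\infty\}$, so $\mu_x\neq0$. The function $x\mapsto\mu_x(\psi)$ is continuous for each $\psi\in C_c(N)$. The conformality of $\nu$ gives
\[
\mu_{xn_w}(E)=\mu_x(E+w),\qquad\mu_{x\ell}(E)=|\ell|^{-\delta}\mu_x(\ell E).
\]

Let $K$ be the stabilizer of $o$, and let $\tilde\nu$ be the lift of $\nu_o$ under $K\to\partial\HH^{d+1}$, $\kappa\mapsto\kappa\infty$, that is invariant on the fibres. The measure
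\[
d\tau(\kappa a_yN)=y^{\delta-1}\,dy\,d\tilde\nu(\kappa)
\]
on $G/N$ is $\Gamma$-invariant and has no atoms. The Burger-Roblin measure $m$ and the Bowen-Margulis-Sullivan measure $\sigma$ are the measures on $\Gamma\backslash G$ induced by
\begin{equation}\label{defs}
\begin{split}
\tilde m(F)&=\int_{G/N}\int_NF(gn_v)\,dv\,d\tau(gN),\\
\tilde\sigma(F)&=\int_{G/N}\int_NF(gn_v)\,d\mu_g(v)\,d\tau(gN).
\end{split}
\end{equation}
The measure $m$ is $N$-invariant, vanishes on each $N$-orbit, and satisfies $m(E\ell)=|\ell|^{\delta-d}m(E)$. The measure $\sigma$ is $L$-invariant, with support $\{\Gamma g:g0,\,g\infty\in\Lambda\}$. We scale $\nu$ so that $\sigma$ is a probability measure.

The following is the only deep result that we use. For $d\geq2$ it is \cite[Theorems 1.1 and 1.2]{Winter}. For $d=1$ the two statements are due to Babillot \cite{Bab} and Roblin \cite{Roblin}, respectively.

\begin{thm}\label{input}
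Let $\Gamma$ be admissible. Then the flow $\{a_T\}$ is mixing on $(\Gamma\backslash G,\sigma)$, and $N$ is ergodic on $(\Gamma\backslash G,m)$.
\end{thm}

\subsection{Products}
We return to $X=\prod X_i$. Put $\sigma=\bigotimes\sigma_i$, $\tau=\bigotimes\tau_i$, $\mu_x=\bigotimes\mu_{x_i}$ and $a_T=(a_T,\dots,a_T)$. Formulas \eqref{comm} and \eqref{defs} remain valid, and
\begin{gather}
\mu_{xn_w}(E)=\mu_x(E+w),\qquad\mu_{x\ell}(E)=\prod_i|\ell_i|^{-\delta_i}\,\mu_x(\ell E),\label{mueq}\\
m(E\ell)=\prod_i|\ell_i|^{-c_i}\,m(E),\qquad m(Ea_T)=T^{-c}m(E).\label{meq}
\end{gather}
By Theorem \ref{input}, the flow $\{a_T\}$ is mixing on $(X,\sigma)$. By the same theorem and Fubini's theorem, an $N_i$-invariant function in $L^\infty(X,m)$ is independent of $x_i$. In particular, $N$ is ergodic on $(X,m)$.

\begin{lem}\label{exchange}
$ $
\begin{enumerate}
\item An $N$-invariant Borel subset of $X$ is $m$-null if and only if it is $\sigma$-null.
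\item For every non-negative Borel function $F$ on $X\times N$,
\[
\int_X\int_NF(x,v)\,d\mu_x(v)\,dm(x)=\int_X\int_NF(xn_v,-v)\,dv\,d\sigma(x).
\]
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{defs} and the fact that $\mu_g\neq0$, both conditions in (1) say that the corresponding set of $N$-cosets is $\tau$-null.

For (2), first let $F$ be defined on $\prod G_i\times N$, and use $\tilde m$ and $\tilde\sigma$. By \eqref{defs} and \eqref{mueq}, both sides equal
\[
\iiint F(gn_w,u-w)\,d\mu_g(u)\,dw\,d\tau(gN).
\]
Now apply this identity to $(g,v)\mapsto\one_{\mathcal F}(g)F(\Gamma g,v)$, where $\mathcal F$ is a fundamental domain for $\Gamma=\prod\Gamma_i$, and unfold the right-hand side.
\end{proof}

\begin{lem}\label{hopf}
There is a compact set $\Omega_0\subset X$ such that $m$-almost every $x$ has the following properties.
\begin{enumerate}
\item For all $\varphi\in C_c(X)$,
\[
\lim_{R\to\infty}\frac1{\log R}\int_1^R\varphi(xa_T)\,\frac{dT}{T}=\sigma(\varphi).
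\]
\item The positive integers $j$ with $xa_{2^j}\in\Omega_0$ form an infinite sequence $j_1<j_2<\cdots$, and $j_{q+1}/j_q\to1$.
\end{enumerate}
\end{lem}
\begin{proof}
By Birkhoff's theorem, (1) holds for $\sigma$-almost every $x$. Since $xn_va_T=xa_Tn_{v/T}$ and $\varphi$ is uniformly continuous, the set on which (1) holds is $N$-invariant. It is thus $m$-conull, by Lemma \ref{exchange}.

Fix $\varphi\geq0$ with $\sigma(\varphi)>0$, and let $\Omega_0=(\supp\varphi)\{a_T:\frac12\leq T\leq1\}$. If $xa_{2^j}\notin\Omega_0$, then $\varphi(xa_T)=0$ for $2^j\leq T\leq2^{j+1}$. So if (2) fails, there are $\theta>0$ and arbitrarily large $R$ such that $\varphi(xa_T)$ vanishes for $R\leq T\leq R^{1+\theta}$. This contradicts (1).
\end{proof}

\subsection{Integrals over horospherical balls}
For geometrically finite groups, it is known that $\mu_x(B_T)$ is the exact order of magnitude of horospherical integrals \cite{MS1,MO2}. We need only an upper bound.

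\begin{lem}\label{ball}
Suppose that $k=1$. Let $\Omega\subset X$ be compact and $\epsilon>0$. For $m$-almost every $x$,
\[
\int_{B_T}\one_\Omega(xn_v)\,dv\ll_{x,\Omega,\epsilon}T^{\delta+\epsilon}\qquad\forall\,T\geq1.
\]
\end{lem}
\begin{proof}
The measures $\mu_y$ are non-zero and vary continuously. Hence there are $r,\eta>0$ such that $\mu_y(B_r)\geq\eta$ for all $y\in\Omega$. By \eqref{mueq},
\[
\eta\int_{B_T}\one_\Omega(xn_v)\,dv\leq\int_{B_T}\mu_x(B_r+v)\,dv\leq\vol(B_r)\,\mu_x(B_{T+r}).
\]
Let $x$ be as in Lemma \ref{hopf}. Since $\mu_y(B_1)$ is bounded for $y\in\Omega_0$, we have
\[
\mu_x(B_{2^{j}})=2^{j\delta}\mu_{xa_{2^{j}}}(B_1)\ll2^{j\delta}\qquad\text{for }j=j_1,j_2,\dots.
\]
The smallest such $j$ with $2^j\geq T+r$ satisfies $2^j=T^{1+o(1)}$, and the lemma follows.
\end{proof}

\section{Divergent Orbits}\label{divsec}
In this section and the next, $V$ is a linear subspace of $N$, and $V_I:=V\cap N_I$. We start with an elementary case of the power counting theorem, cf.\ \cite{Wein}.

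\begin{lem}\label{power}
Let $b_1,\dots,b_k\in\RR$ and $s\geq0$. Assume that $\dim V_I<s+\sum_{i\in I}b_i$ for all non-empty $I\subset[k]$. Then
\[
\int_V(1+|v|)^{-s}\prod_i(1+|v_i|)^{-b_i}\,dv<\infty.
\]
\end{lem}
\begin{proof}
Split $V$ into the sets on which $2^{r_i}\leq1+|v_i|<2^{r_i+1}$ for all $i$, where the $r_i$ are non-negative integers. By symmetry it suffices to sum over $r_1\geq\dots\geq r_k\geq r_{k+1}:=0$.

Let $V_j=V_{\{1,\dots,j\}}$, $V_0=0$ and $D_j=\dim V_j$. Choose a basis of $V$ adapted to this flag. The $D_j-D_{j-1}$ coordinates introduced at step $j$ vanish on $V_{j-1}$. They are therefore linear functions of $(v_j,\dots,v_k)$, and are $O(2^{r_j})$ on the set indexed by $(r_i)$. The integral over this set is thus $O(2^{Q})$, where
\begin{align*}
Q&=-sr_1+\sum_{j=1}^kr_j(D_j-D_{j-1}-b_j)\\
&=\sum_{j=1}^k(r_j-r_{j+1})(D_j-s-b_1-\dots-b_j).
\end{align*}
Each difference $r_j-r_{j+1}$ has a negative coefficient, so the sum over $(r_i)$ converges.
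\end{proof}

\begin{prop}\label{converge}
Let $s\geq0$ satisfy $s>\dim V_I-c(I)$ for all non-empty $I\subset[k]$. Then for every compact $\Omega\subset X$ and $m$-almost every $x$,
\[
\int_V\one_\Omega(xn_v)(1+|v|)^{-s}\,dv<\infty.
\]
\end{prop}
\begin{proof}
We may assume that $\Omega=\prod\Omega_i$. Let $L_i'=\{\ell\in L_i:1\leq|\ell|\leq2\}$ and $L'=\prod L_i'$, both with Haar measure. Put $\Omega_i'=\Omega_i(L_i')^{-1}$. By \eqref{comm} we have $x\ell n_v=xn_{\ell v}\ell$, so
\[
\one_\Omega(x\ell n_v)\leq\prod_i\one_{\Omega'_i}(x_in_{\ell_iv_i})\qquad\forall\,\ell\in L'.
\]
For $v_i\neq0$, the image of the measure on $L_i'$ under $\ell\mapsto\ell v_i$ is supported in the ball of radius $2|v_i|$, and has density $O(|v_i|^{-d_i})$. Lemma \ref{ball} therefore gives, for $\epsilon>0$ and almost every $x_i$,
\[
\int_{L_i'}\one_{\Omega_i'}(x_in_{\ell v_i})\,d\ell\ll_{x_i,\epsilon}(1+|v_i|)^{-c_i+\epsilon}\qquad\forall\,v_i\in N_i.
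\]
(For $|v_i|\leq1$ this bound is trivial.) If $\epsilon$ is small enough, Lemma \ref{power} applies with $b_i=c_i-\epsilon$. Hence, for almost every $x$,
\[
\int_{L'}\int_V\one_\Omega(x\ell n_v)(1+|v|)^{-s}\,dv\,d\ell<\infty.
\]
By Fubini's theorem there is an $\ell$ for which the inner integral is finite for almost every $x$. Since $\ell$ preserves the class of $m$, the proposition follows.
\end{proof}

\begin{cor}\label{divcor}
If $\dim V_I<c(I)$ for all non-empty $I\subset[k]$, then $m$-almost every point is $V$-divergent.
\end{cor}
\begin{proof}
Apply Proposition \ref{converge} with $s=0$ to an exhaustion of $X$ by compact sets. If $xn_v$ lies in a compact set $\Omega$ for an unbounded set of $v\in V$, then the orbit spends infinite time in the compact set $\Omega\{n_u:u\in B_1\}$. This happens only for a null set of $x$.
\end{proof}

\section{Recurrence}\label{recsec}
\subsection{$V$-bounded functions}
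We call a Borel function $f:X\to[0,\infty]$ \emph{$V$-bounded} if $0<m(f)<\infty$ and
\[
\sup_{y\in X}\int_Vf(yn_v)\,dv<\infty.
\]

\begin{lem}\label{bounded}
$ $
\begin{enumerate}
\item If some lattice in $V$ is not recurrent, then a $V$-bounded function exists.
\item If a $V$-bounded function exists on $X$, then for each non-empty $I\subset[k]$ a $V_I$-bounded function exists on $X_I$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $H$ be the lattice. There are a Borel set $E$ and $R>0$ such that the set
\[
\{x\in E:xn_h\notin E\text{ for all }h\in H\text{ with }|h|>R\}
\]
has positive measure. Let $W$ be a Borel subset of it with $0<m(W)<\infty$. For every $y$, the set $\{h\in H:yn_h\in W\}$ has diameter at most $R$, and hence bounded cardinality. Integrating over a fundamental domain for $H$ in $V$ shows that $\one_W$ is $V$-bounded.

(2) Let $f$ be $V$-bounded, and let $B$ be the unit ball in the orthogonal complement of $V_I$ in $V$. Then $f'(y)=\int_Bf(yn_w)\,dw$ is $V_I$-bounded on $X$. By Fubini's theorem, we can fix the coordinates outside $I$ so that the restriction of $f'$ to $X_I$ has finite positive integral.
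\end{proof}

\subsection{The mean Patterson-Sullivan measure}
Define a Borel measure on $N$ by
\[
\lambda(E):=\int_X\mu_x(E)\,d\sigma(x).
\]

\begin{lem}\label{tube}
Assume that $\dim V\geq c$, and that $V$ contains a vector $v^0$ whose components $v_i^0$ are all non-zero. Then the tube
\[
Z=\{v+w:v\in V,\ w\in V^\perp,\ |w|<1\}
\]
has $\lambda(Z)=\infty$.
\end{lem}
\begin{proof}
The orbit $\mathcal O=Lv^0$ is an open cone. It is the product of sets $\mathcal O_i$, where $\mathcal O_i=N_i\setminus\{0\}$ if $d_i\geq2$, and $\mathcal O_i$ is a half-line if $d_i=1$.

We first show that $\lambda(\mathcal O)>0$. Take three distinct points of $\Lambda_i$. Choose $g\in G_i$ sending $0$ and $\infty$ to the first two, in such an order that the third lies in $g\mathcal O_i$. Then $\Gamma_ig\in\supp\sigma_i$ and $\mu_g(\mathcal O_i)>0$. By continuity, $\int\mu_{x_i}(\mathcal O_i)\,d\sigma_i>0$. Taking the product over $i$ proves the claim.

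Since $\sigma$ is $L$-invariant, \eqref{mueq} gives $\lambda(\ell E)=\prod_i|\ell_i|^{\delta_i}\lambda(E)$. Suppose that $\lambda(Z)<\infty$. The $L$-translates of the open set $Z\cap\mathcal O$ cover $\mathcal O$, so $\lambda$ is locally finite on $\mathcal O$. Thus $\prod_i|u_i|^{-\delta_i}\,d\lambda(u)$ is a non-zero invariant Radon measure on the homogeneous space $\mathcal O$. It must be proportional to $\prod_i|u_i|^{-d_i}\,du$. Hence, for some $C>0$,
\[
d\lambda(u)=C\prod_i|u_i|^{-c_i}\,du\geq C|u|^{-c}\,du\qquad\text{on }\mathcal O.
\]
There are an open cone $\mathcal C\subset V$ around $v^0$ and $R>0$ such that $v+w\in\mathcal O$ whenever $v\in\mathcal C$, $|v|\geq R$ and $|w|<1$. Therefore
\[
\lambda(Z)\gg\int_{\{v\in\mathcal C:\,|v|\geq R\}}(1+|v|)^{-c}\,dv.
\]
The integral diverges because $\dim V\geq c$, which is a contradiction.
\end{proof}

\begin{prop}\label{recprop}
If $\dim V_I\geq c(I)$ for some non-empty $I\subset[k]$, then every lattice in $V$ is recurrent.
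\end{prop}
\begin{proof}
Choose $I$ minimal with this property. Note that $V_I\neq0$, as $c(I)>0$. By minimality, $V_I$ is not contained in $N_{I'}$ for any $I'\subsetneq I$. It therefore contains a vector whose components in $I$ are all non-zero. By Lemma \ref{bounded}, it is enough to show that there is no $V_I$-bounded function on $X_I$. Replacing $X$ by $X_I$ and $V$ by $V_I$, we may assume that the hypotheses of Lemma \ref{tube} hold.

Suppose that $f$ is $V$-bounded, and normalize it so that $m(f)=1$. For $T\geq1$ put $f_T(x)=T^cf(xa_T^{-1})$. By \eqref{meq},
\begin{equation}\label{push}
\int_X\Phi f_T\,dm=\int_X\Phi(xa_T)f(x)\,dm(x)\qquad\forall\,\Phi\in C_c(X).
\end{equation}
Since $n_va_T^{-1}=a_T^{-1}n_{Tv}$, we also have
\[
\int_Vf_T(yn_v)\,dv=T^{c-\dim V}\int_Vf(ya_T^{-1}n_v)\,dv.
\]
As $\dim V\geq c$, this is bounded uniformly in $y$ and $T\geq 1$. Hence there is a constant $C_0$ such that
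\begin{equation}\label{tubebd}
\int_Zf_T(yn_u)\,du\leq C_0\qquad\forall\,y\in X,\ T\geq1.
\end{equation}

Let $\psi\in C_c(N)$ satisfy $0\leq\psi\leq\one_Z$, and let $\varphi\in C_c(X)$ be non-negative. Define $\Phi\in C_c(X)$ by
\[
\Phi(x)=\int_N\varphi(xn_{-u})\psi(u)\,du.
\]
By \eqref{push}, the $N$-invariance of $m$, and \eqref{tubebd},
\[
\int_X\Phi(xa_T)f(x)\,dm(x)=\int_X\varphi(x)\int_Nf_T(xn_u)\psi(u)\,du\,dm(x)\leq C_0\,m(\varphi).
\]
Average this over $1\leq T\leq R$ with respect to $dT/T$, and let $R\to\infty$. Lemma \ref{hopf}(1) and dominated convergence give $\sigma(\Phi)\leq C_0\,m(\varphi)$. By Lemma \ref{exchange}(2), this says that
\[
\int_X\varphi(x)\mu_x(\psi)\,dm(x)\leq C_0\,m(\varphi).
\]
Since $\varphi$ is arbitrary and $x\mapsto\mu_x(\psi)$ is continuous, $\mu_x(\psi)\leq C_0$ for all $x\in\supp m$. The set $\supp m$ is $N$-invariant, so it is $\sigma$-conull by Lemma \ref{exchange}(1). Thus $\lambda(\psi)\leq C_0$. Letting $\psi$ increase to $\one_Z$, we obtain $\lambda(Z)\leq C_0$. This contradicts Lemma \ref{tube}.
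\end{proof}

\section{A Mautner Phenomenon}\label{mautsec}
\begin{prop}\label{mautner}
Let $H<N$ be discrete and recurrent, and let $F\in L^\infty(X,m)$ be $H$-invariant. Then there is an $i\in[k]$ such that $F$ is independent of $x_i$.
\end{prop}
\begin{proof}
Since $H$ is countable, we may take $F$ to be a bounded Borel function with $F(xn_h)=F(x)$ for \emph{all} $x\in X$ and $h\in H$.

Let $\mathcal B=L^1(N,e^{-|u|}du)$. The translations $(\theta_w\Psi)(u)=\Psi(u+w)$ form a strongly continuous group of operators on $\mathcal B$, and $\|\theta_w\|\leq e^{|w|}$. Define $F_x\in\mathcal B$ by $F_x(u)=F(xn_u)$. The map $x\mapsto F_x$ is bounded and Borel. It satisfies
\begin{equation}\label{equivar}
F_{xn_w}=\theta_wF_x\quad(w\in N),\qquad F_{xn_h}=F_x\quad(h\in H).
\end{equation}

The Lie algebra of $L_i$ is the matrix algebra $\mathfrak l_i=\RR\,\mathrm{Id}\oplus\mathfrak{so}(d_i)$. Let $U_i$ be its unit ball for the operator norm, and put
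\[
\omega_i(x,r)=\int_{U_i}\|F_{x\exp(rY)}-F_x\|\,dY.
\]
For each $x$, Lebesgue's differentiation theorem applies to the $\mathcal B$-valued function $\ell\mapsto F_{x\ell}$ on $L_i$. It shows that $\omega_i(x\ell,2^{-j})\to0$ as $j\to\infty$, for almost every $\ell\in L_i$. By Fubini's theorem and \eqref{meq}, it follows that $\omega_i(x,2^{-j})\to0$ for $m$-almost every $x$. By Egorov's theorem, $X$ is, up to a null set, a countable union of Borel sets on each of which this convergence is uniform for all $i$.

Let $E$ be one of these sets. By recurrence, for almost every $x\in E$ there is a sequence of elements $h\in H$ with $xn_h\in E$ and $|h|\to\infty$. Fix such an $x$. After passing to a subsequence, $|h_i|\to\infty$ for some fixed $i$. For each $h$ in the sequence, let $r=2^{-j}$ be such that $\frac12<r|h_i|\leq1$. Then $r\to0$, and after passing to a further subsequence, $rh_i\to b$ for some $b\in N_i\setminus\{0\}$.

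Let $y=xn_h$. For $Y\in U_i$, write $\ell=\exp(rY)\in L_i$ and
\[
w=\ell^{-1}h-h=\exp(-rY)h_i-h_i\in N_i.
\]
Then $|w|\leq2$ once $r\leq1$, and $w\to-Yb$ along the sequence. By \eqref{comm} we have $y\ell=x\ell\,n_wn_h$. So \eqref{equivar} gives $F_{y\ell}=\theta_wF_{x\ell}$ and $F_y=F_x$. Consequently,
\[
\|\theta_wF_x-F_x\|\leq e^2\|F_x-F_{x\ell}\|+\|F_{y\ell}-F_y\|.
\]
The integral of the right-hand side over $Y\in U_i$ is $e^2\omega_i(x,r)+\omega_i(y,r)$. This tends to zero, because both $x$ and $y$ lie in $E$. In the limit we find
\[
\int_{U_i}\|\theta_{-Yb}F_x-F_x\|\,dY=0.
\]
The integrand is continuous, so $\theta_{Yb}F_x=F_x$ for all $Y\in U_i$. The linear map $Y\mapsto Yb$ sends $\mathfrak l_i$ onto $N_i$. Hence $F_x$ is fixed by a neighbourhood of $0$ in $N_i$, and thus by all of $N_i$.

We have shown that the Borel sets
\[
X(i)=\{x\in X:\theta_wF_x=F_x\text{ for all }w\in N_i\},\qquad i\in[k],
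\]
cover almost all of $X$. They are $N$-invariant by \eqref{equivar}, and $N$ is ergodic, so one of them is conull. For this $i$, Fubini's theorem shows that $F$ is $N_i$-invariant. It is therefore independent of $x_i$.
\end{proof}

\section{Proofs of Theorems \ref{ergthm}, \ref{recthm} and \ref{decthm}}\label{proofsec}
Any subgroup of $N$ contains a basis of its linear span, and hence a lattice in that span. We use this fact without further comment.

\subsection*{Proof of Theorem \ref{recthm}}
If (2) holds, then a lattice of $V$ contained in $H$ is recurrent by Proposition \ref{recprop}, and (1) follows. Moreover, on a bounded neighbourhood of $V_I$ in $V$ the integrand in (3) is $\gg(1+|v|)^{-c(I)}$. Since $\dim V_I\geq c(I)$, (3) holds.

If (2) fails, then almost every point is $V$-divergent by Corollary \ref{divcor}. Taking $E$ to be a compact set of positive measure, we see that (1) fails. By Lemma \ref{power} with $s=0$ and $b_i=c_i$, (3) fails as well. \qed

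\subsection*{Proof of Theorem \ref{decthm}}
For $I\subset J\subset[k]$, the kernel of the projection $p_J(V)\to p_{J\setminus I}(V)$ is $p_J(V)\cap N_I$. Therefore
\[
\dim\big(p_J(V)\cap N_I\big)-c(I)=\rho(J)-\rho(J\setminus I).
\]
So for non-empty $J$, condition (2) of Theorem \ref{recthm} fails for $p_J(V)$ on $X_J$ if and only if
\begin{equation}\label{strict}
\rho(J)<\rho(J')\qquad\text{for all }J'\subsetneq J.
\end{equation}
The set $J_*$ satisfies \eqref{strict} by its definition. This proves the first assertion (which is trivial if $J_*=\emptyset$).

Pullbacks of $p_{J_*}(H)$-invariant functions are clearly $H$-invariant. Conversely, let $F$ be $H$-invariant, and let $J$ be the set of indices $j$ such that $F$ is not independent of $x_j$. Then $F$ is the pullback of a $p_J(H)$-invariant function on $X_J$. We must show that $J\subset J_*$, and we may assume that $J\neq\emptyset$.

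Choose a lattice of $p_J(V)$ inside $p_J(H)$. By Proposition \ref{mautner} and the definition of $J$, this lattice is not recurrent on $X_J$. By Theorem \ref{recthm}, $J$ satisfies \eqref{strict}. On the other hand, submodularity and the minimality of $\rho(J_*)$ give
\[
\rho(J\cap J_*)\leq\rho(J)+\rho(J_*)-\rho(J\cup J_*)\leq\rho(J).
\]
Comparing with \eqref{strict}, we conclude that $J\cap J_*=J$. \qed

\subsection*{Proof of Theorem \ref{ergthm}}
Since $\rho(\emptyset)=0$, the condition in the theorem says that $J_*=\emptyset$. In this case $H$ is ergodic, by Theorem \ref{decthm}.

Suppose that $J_*\neq\emptyset$ and that $H$ is ergodic. Then $V_*=p_{J_*}(V)$ is ergodic on $X_{J_*}$. The $V_*$-saturation of any open set meeting $\supp m_{J_*}$ is thus conull. It follows that the closure of almost every $V_*$-orbit contains $\supp m_{J_*}$. But almost every orbit is closed, by Theorem \ref{decthm}, and every orbit has measure zero. This is a contradiction. \qed

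\subsection*{Proof of Corollary \ref{surfcor}}
Let $t=(t_1,\dots,t_k)$, and take $H=\RR t$ or $H=\ZZ t$, so that $V=\RR t$. Then $\dim p_J(V)=1$ for all $J\neq\emptyset$, and $V\cap N_I=0$ for all $I\neq[k]$. The conditions in Theorem \ref{ergthm} and Theorem \ref{recthm}(2) therefore both reduce to $\sum_i(1-\delta_i)\leq1$. For $k$ copies of one surface, this reads $k\leq1/(1-\delta)$. \qed

\section{Proof of Theorem \ref{growththm}}\label{growthsec}
Write $\beta=\dim V-c$ and $S_T(x)=\int_{V\cap B_T}f(xn_v)\,dv$. By Theorem \ref{ergthm}, we have $\beta\geq0$, and for every $I\subset[k]$,
\[
\dim V_I-c(I)=\dim V-\dim p_{[k]\setminus I}(V)-c(I)\leq\beta.
\]
Proposition \ref{converge} thus applies to every $s>\beta$. It gives $S_T(x)\ll_{x,s}T^s$ for almost every $x$, which is the upper bound.

We turn to the lower bound. By ergodicity, almost every $V$-orbit meets the open set $\{f>0\}$. Hence $S_T(x)$ is non-decreasing and eventually positive, which settles the case $\beta=0$.

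Suppose that $\beta>0$, and fix $0<\eta<\beta$. Choose $\alpha>0$ so that the compact set $E=\{f\geq\alpha\}$ has positive measure. With $\Omega_0$ as in Lemma \ref{hopf}, define
\[
E_T=\big\{x\in E:\ xa_T\in\Omega_0,\ \ \vol\{v\in V\cap B_{2T}:xn_v\in E\}\leq T^{\beta-\eta}\big\}.
\]
Let $y\in X$, and suppose that $yn_{v_0}\in E_T$ for some $v_0\in V\cap B_T$. Applying the definition of $E_T$ to this point gives
\[
\vol\{v\in V\cap B_T:yn_v\in E_T\}\leq T^{\beta-\eta}.
\]
Moreover, $ya_T=yn_{v_0}a_Tn_{-v_0/T}$ lies in the compact set $\Omega_1=\Omega_0\{n_u:u\in B_1\}$. Using the $N$-invariance of $m$ and \eqref{meq}, we obtain
\begin{align*}
m(E_T)\vol(V\cap B_T)&=\int_X\int_{V\cap B_T}\one_{E_T}(yn_v)\,dv\,dm(y)\\
&\leq T^{\beta-\eta}\,m(\Omega_1a_T^{-1})=T^{\dim V-\eta}\,m(\Omega_1).
\end{align*}
Hence $m(E_T)\ll T^{-\eta}$. By the Borel-Cantelli lemma, almost every $x\in E$ lies in only finitely many of the sets $E_{2^j}$. With the sequence $j_q$ of Lemma \ref{hopf}(2), such an $x$ satisfies
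\[
S_{2^{j_q+1}}(x)\geq\alpha\,2^{j_q(\beta-\eta)}\qquad\text{for all large }q.
\]
Since $j_{q+1}/j_q\to1$ and $S_T(x)$ is monotone in $T$, it follows that
\[
\liminf_{T\to\infty}\frac{\log S_T(x)}{\log T}\geq\beta-\eta
\]
for almost every $x\in E$. The left-hand side is a $V$-invariant function of $x$, so by ergodicity the inequality holds almost everywhere on $X$. Letting $\eta\to0$ completes the proof. \qed

\end{document}
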